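\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ot}{\otimes}
\newcommand{\Om}{\Omega}
\newcommand{\un}{\underline}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
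\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{A converse to $K(n)$-local duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper comes out of a question suggested by Strickland's inner product
on $K(n)^*BG$~\cite{st:kld}: how much does this duality have to do with
finite groups? The inner product is built from the transfer for the diagonal
of $BG$. Hopkins and Lurie~\cite{holu:akl} saw that the construction can be
iterated, because duality for the loop spaces of $X$ supplies a transfer for
the diagonal of $X$. They obtained duality for every \emph{$\pi$-finite}
space, meaning a space with finitely many components and finitely many
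nonzero homotopy groups, all of them finite. Thus $\pi$-finiteness is
sufficient for such a tower of dualities. We show that $K(n)$-locally it is
also necessary, and that one need not even assume that there is a space to
begin with.

There are three main results. Suppose for the moment that the prime $p$ is
odd. The first result (Theorem~\ref{thm-spaces}) concerns an arbitrary loop
space $G$. If $K(n)_*\Om^jG$ has finite rank for $0\leq j\leq n+2$, as it
must if these spaces satisfy duality, then the map from $G$ to its
$\pi$-finite Postnikov section $\tau_{\leq n}G$ is a $K(n)$-equivalence.

The second result (Theorem~\ref{thm-algebras}) concerns a $K(n)$-local
commutative algebra $R$ over a Morava $E$-theory with uncountable
algebraically closed residue field. Suppose that $R$ is dualisable over its
higher Hochschild homology $R\ot S^j$ for $-1\leq j\leq n+2$. Then $R$ is
the cochain algebra $E^X$ of a $\pi$-finite space. One can take $X$ to be
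$n$-truncated with homotopy groups of $p$-power order. It is then unique,
and every such space occurs. When $n=1$ these spaces are finite groupoids
and $\pi_0E^X$ is a completed representation ring, so finite $p$-groups are
recovered from a duality condition on ring spectra.

At $p=2$ we prove both results under an additional evenness hypothesis. The
third result (Theorem~\ref{thm-cartier}) holds at all primes and has no
hypothesis about iterated duality. It says that every finite flat
$E_\infty$ group scheme over $E$ comes from a $\pi$-finite infinite loop
space. This is a height $n$ form of Cartier's theorem that finite group
schemes in characteristic zero are \'etale.

The closest earlier work goes in the other direction, from spaces to
algebras. Hopkins and Lurie proved an Eilenberg--Moore theorem for the
spaces $X$ above (see also~\cite{bcsy:cft}). Together with a calculation of
Burklund, Schlank and Yuan~\cite{bsy:cn}, this shows that $X\mapsto E^X$ is
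fully faithful on them. Our second result identifies the essential image, in
the spirit of Mandell's theorem for ordinary cochains~\cite{ma:eia}. Galois
extensions of $E$, which correspond to discrete $X$, were treated
in~\cite{bari:gel,ma:ggs}. Many spaces that are $K(n)$-equivalent to finite
Postnikov systems were found by Hopkins, Ravenel and Wilson~\cite{hrw:mha}.
Buchstaber and Lazarev~\cite{bula:dmp} used Dieudonn\'e theory to study the
$p$-divisible groups attached to Eilenberg--Mac~Lane spaces.

In Section~\ref{sec-schemes} we set up some geometric language and list the
theorems about $\pi$-finite spaces that we quote. Section~\ref{sec-powers}
adapts an argument of Carmeli, Schlank and Yanovski~\cite{csy:ach} with
extended powers. In Section~\ref{sec-bar} we show that finiteness of a group
and of its loop group forces both to be even. Section~\ref{sec-ghosts}
contains the main new point. Looping reverses parity, so a string of even
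loop groups gives a string of maps of algebras that are zero on homotopy
groups. We deduce from Rezk's Koszul theorem~\cite{re:rpo} that $n+2$ such
maps have null composite, and so the string of loop groups must stop. We
apply this to algebras in Section~\ref{sec-algebras}, to commutative group
schemes in Section~\ref{sec-cartier}, and to spaces in
Section~\ref{sec-loops}. Section~\ref{sec-warnings} records some limitations
of the results.

\section{Algebras and schemes}
\label{sec-schemes}

Fix a prime $p$, an integer $n>0$, and an uncountable algebraically closed
field $k$ of characteristic $p$. Let $E$ be Morava $E$-theory of height $n$
with residue field $k$, and put $E_0=\pi_0E$. We work in the
$\infty$-category $\CM$ of $K(n)$-local $E$-modules, so all tensor products
and colimits are localised. We write $E[X]$ and $E^X$ for the chains and
cochains of a space $X$.

Let $K$ be the quotient of $E$ by the maximal ideal of $E_0$. It has a
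homotopy associative product, which we take to be commutative if $p$ is
odd~\cite{st:pmm}. We regard $K_*M=\pi_*(K\ot M)$ as a $\Z/2$-graded vector
space over $k$. This functor is conservative and satisfies the K\"unneth
formula. The groups $K_*X=K_*E[X]$ and $K^*X=K_*E^X$ are the usual Morava
$K$-groups of $X$, with scalars extended and grading reduced modulo two.

We call $M$ \emph{finite} if $K_*M$ has finite dimension, and \emph{even} if
$K_*M$ has no odd part. The finite modules are the dualisable ones, and the
even modules are the sums of copies of $E$;
see~\cite[Section 8]{host:mkl} and~\cite[Section 10]{ma:ggs}.

\begin{definition}
 An \emph{algebra} is a commutative algebra object of $\CM$. The category of
 \emph{schemes} is the opposite category. We write $\CX=\spec(R)$ and
 $\CX(A)=\Map(R,A)$, and we call $R$ the algebra of functions on $\CX$. A
 \emph{point} is a map from $*=\spec(E)$. A map $\spec(R')\to\spec(R)$ is
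 \emph{finite} if $R'$ is a dualisable $R$-module. A scheme is finite, or
 even, if its algebra of functions is so. A \emph{group scheme} is a
 grouplike $E_1$-monoid in schemes.
\end{definition}

Finite maps are stable under pullback. If $R$ is finite then $\pi_0R$ is a
finite product of local rings, and $\spec(R)$ splits accordingly into
\emph{components}. A pointed scheme $\CX=\spec(R)$ has a loop group
$\Om\CX=\spec(E\ot_RE)$, which depends only on the component of the
basepoint. For a space $X$ we put $\un{X}=\spec(E^X)$, so that
\[ \Map(\un{X},\CY)=\Map(X,\CY(E)). \]
We also have mapping schemes $\CX^{S^j}=\spec(R\ot S^j)$, where $S^{-1}$ is
empty.

\begin{definition}
 An algebra $R$ is \emph{$m$-dualisable} if it is a dualisable module over
 $R\ot S^j$ for $-1\leq j\leq m-2$. Equivalently, the iterated diagonals
 $\CX\to\CX^{S^j}$ of $\CX=\spec(R)$ are finite in this range.
\end{definition}

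\begin{remark}
 Every Frobenius algebra is $1$-dualisable, and $2$-dualisable algebras are
 usually called smooth and proper. The terminology follows Lurie's criterion
 for an algebra to give a framed topological field theory of dimension
 $m$~\cite[Section 4.1]{lu:ctf}. We make no use of field theories.
\end{remark}

\begin{definition}
 Let $\CF$ be the $\infty$-category of spaces with finitely many components,
 such that the groups $\pi_j$ are finite $p$-groups for $1\leq j\leq n$ and
 vanish for $j>n$.
\end{definition}

We quote the following results.

\begin{theorem}\label{thm-quoted}\leavevmode
 \begin{itemize}
  \item[(a)] \textup{(Ravenel--Wilson~\cite{rawi:mke}.)} The space
   $K(\pi,j)$ is $K(n)$-acyclic if $j\geq n+2$, or if $j=n+1$ and $\pi$ is
   finite.
  \item[(b)] \textup{(Hopkins--Lurie~\cite[Section 5]{holu:akl}.)} If $X$ is
   $\pi$-finite then $E^X$ is finite. If $X\in\CF$ then global sections give
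   a symmetric monoidal equivalence from $\CM$-valued local systems on $X$
   to $E^X$-modules. There is an equivalence of algebras
   $E^{K(\Z/p,n)}\simeq E[\Z/p]$.
  \item[(c)] \textup{(Burklund--Schlank--Yuan~\cite[Sections 6 and
   8]{bsy:cn}.)} The space of algebra maps $E[\Z/p]\to E$ is a $K(\Z/p,n)$.
   As $k$ is uncountable, every nonzero $\aleph_1$-compact algebra admits a
   map to $E$.
 \end{itemize}
\end{theorem}

\begin{corollary}\label{cor-constant}
 Every nonempty finite scheme has a point. On $\CF$, the functor
 $X\mapsto\un{X}$ preserves finite limits and sends all maps to finite maps.
 Moreover $X\to\un{X}(E)$ is an equivalence for $X\in\CF$, so the functor is
 fully faithful.
\end{corollary}
\begin{proof}
 A finite algebra is the realisation of its bar resolution by free algebras
 on $\aleph_1$-compact modules. It is therefore $\aleph_1$-compact, and the
 first claim follows from~(c).

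 For a map $Y\to X$ in $\CF$, the $E^X$-module $E^Y$ corresponds under~(b)
 to the local system of cochains on the fibres. Its stalks are dualisable
 and satisfy the K\"unneth formula. This proves the second claim.

 The last claim is clear for finite sets. For $X=K(\Z/p,n)$, both $X$ and
 $\un{X}(E)$ are of type $K(\Z/p,n)$ by~(b) and~(c). The map between them
 becomes an equivalence after looping $n$ times, so it is an equivalence.
 Looping gives the claim for $K(\Z/p,j)$ with $j\leq n$. By preservation of
 pullbacks, the claim passes from the base and fibres of a fibration to its
 total space, and so it holds throughout $\CF$.
\end{proof}

\section{Extended powers}
\label{sec-powers}

Extended powers lower the $p$-adic valuation of a dimension. This idea is
due to Carmeli, Schlank and Yanovski~\cite{csy:ach}, and we need it in the
following form.

\begin{lemma}\label{lem-powers}
 Let $\CC$ be a presentably symmetric monoidal $\infty$-category, with
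 symmetric monoidal functors $\CM\to\CC$ and $U\colon\CC\to\CM$ that
 preserve colimits. Suppose that an endomorphism of the unit of $\CC$ is
 invertible whenever its image under $U$ is. Let $\CI$ be a class of objects
 closed under retracts, homotopy orbits for actions of $C_p$, and tensor
 products with dualisable objects. If $\CI$ contains a dualisable object $M$
 with $UM$ even and nonzero, then $\CI$ contains the unit.
\end{lemma}
\begin{proof}
 Let $d>0$ be the rank of $UM$. We use induction on the $p$-adic valuation
 of $d$. If $p\nmid d$ then the composite $1\to M\ot M^\vee\to1$ is
 invertible, because $U$ sends it to $d$. Thus $1\in\CI$.

 Otherwise put $M'=(M^{\ot p})_{hC_p}\in\CI$. Homotopy orbits for $C_p$
 agree with homotopy fixed points in $\CM$ by~\cite{grsa:tsv,hosa:tcl}, and
 hence in $\CC$ by~\cite[Section 3]{csy:ach}. It follows that $M'$ is
 dualisable. Write $UM=E[S]$ for a set $S$ of size $d$. Then
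 $UM'=E[(S^p)_{hC_p}]$, which is even of rank
 \[ p^nd+(d^p-d)/p. \]
 The valuation of this number is one less than that of $d$.
\end{proof}

\begin{corollary}\label{cor-descent}
 Let $R\to E$ be a finite map of algebras, with $\pi_0R$ local and $E\ot_RE$
 even. Then $R\to\Tot(E^{\ot_R(\bullet+1)})$ is an equivalence.
\end{corollary}
\begin{proof}
 Let $N$ be the fibre. The functor $U=E\ot_R(-)$ preserves limits and splits
 the cosimplicial object, so $UN=0$. Apply the lemma in $\Mod_R$ with $M=E$,
 taking $\CI$ to be the class of modules whose tensor product with $N$ is
 zero.
\end{proof}

\begin{corollary}\label{cor-unit-finite}
 Let $\CG$ be a finite even scheme with the structure of a grouplike
 $E_\infty$-monoid. Then the unit map $*\to\CG$ is finite.
\end{corollary}
\begin{proof}
 Write $\CG=\spec(H)$. The coproduct gives $\Mod_H$ a second symmetric
 monoidal structure $\star$, with unit $E$, for which the forgetful functor
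 $U$ is symmetric monoidal. As $\CG$ is a group, the shearing map
 $H\ot UN\to H\star N$ is an equivalence. By adjunction $U$ preserves
 function objects. It is also conservative, so $N$ is $\star$-dualisable
 whenever $UN$ is finite. In particular $H$ is $\star$-dualisable.

 Let $\CI$ be the class of $M$ for which $\Hom_H(M,-)\colon\Mod_H\to\CM$
 preserves colimits. These are just the dualisable $H$-modules for the
 ordinary tensor product. The class contains $H$, and it is closed under
 retracts and under $\star$-products with $\star$-dualisable objects. It is
 closed under homotopy orbits because $(-)^{hC_p}$ preserves colimits in
 $\CM$. The lemma shows that $E\in\CI$.
\end{proof}

\section{The bar spectral sequence}
\label{sec-bar}

In this section $B$ is an augmented associative algebra object of $\CM$ of
one of the following kinds.
\begin{itemize}
 \item[(i)] $B$ is the algebra of functions on a finite group scheme $\CG$.
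  Then $E\ot_BE$ is the algebra of functions on $\Om\CG$.
 \item[(ii)] $B=E[\Om G]$, where $G$ is a connected loop space and
  $K_*\Om G$ has finite dimension. Then $E\ot_BE=E[G]$.
\end{itemize}
If $p=2$ we assume throughout the section that $B$ is even.

In both cases $K_*B$ is a finite-dimensional graded-commutative Hopf
algebra. Its local factors are permuted transitively by translations.
By~\cite[Section 14.4]{wa:iag} and~\cite[Theorem 4.5]{ma:fcs}, the factor at
the augmentation has the form
\[ L=k[x_1,\dots,x_d]/(x_1^{p^{m_1}},\dots,x_d^{p^{m_d}})
     \ot\Lambda(u_1,\dots,u_e), \]
with $x_i$ even, $m_i>0$ and $u_j$ odd. The bar spectral sequence for
$K_*(E\ot_BE)$ therefore starts from
\[ \Tor^L(k,k)=\Lambda(\sigma x_i)\ot\Gamma(\phi x_i)\ot\Gamma(\sigma u_j). \]
Here $\sigma x_i$ is odd of filtration one, $\phi x_i$ is even of filtration
two, and $\sigma u_j$ is even of filtration one. It is a spectral sequence
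of Hopf algebras. The coproduct comes from the pinch map of the circle in
case~(i), as in~\cite{anro:has}, and from the diagonal in case~(ii), as
in~\cite{rawi:mke}.

We use the dual spectral sequence, which has
\[ \EE_2=\Ext_L(k,k)=\Lambda(V)\ot k[y_1,\dots,y_d,z_1,\dots,z_e]. \]
The space $V$ is dual to the span of the $\sigma x_i$, and $y_i$ and $z_j$
are dual to $\phi x_i$ and $\sigma u_j$. All these generators are primitive.
If $p=2$, the square of an element of $V$ may be a nonzero linear form in
the $y_i$. The formula, and the one below, then describe a coalgebra and a
module over the polynomial part, and this is all that we use.

\begin{lemma}\label{lem-pages}
 Every page, including $\EE_\infty$, has the form
 \[ \EE_r=\Lambda(V_r)\ot
     k[w_1,\dots,w_{d+e}]/(w_1^{q_1},\dots,w_c^{q_c}). \]
 Here $V_r$ has codimension $c$ in $V$, and the $w_i$ form a basis for the
 span of the $y$'s and $z$'s, homogeneous for the filtration. Each $q_i>1$
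 is a power of $p$, and $w_i^{q_i}$ has filtration at most $r$. The $w_i$
 are permanent cycles, and $d_r(V_r)$ consists of polynomials in them.
\end{lemma}
\begin{proof}
 Suppose that $\EE_r$ has this form. Its primitives are spanned by $V_r$ and
 the elements $w_i^{p^b}$. The differential $d_r$ preserves primitives,
 reverses parity and raises filtration by $r$. All odd primitives have
 filtration one, so $d_rw_i=0$.

 The space $d_r(V_r)$ consists of primitives of filtration $r+1\geq3$. These
 are spanned by elements $w_i^q$ with $i>c$, for a single value $q>1$ and
 for $w_i$ of a single filtration. (Recall that $e=0$ if $p=2$.) As $k$ is
 perfect, they are all $q$'th powers of linear forms. We can thus change the
 $w_i$ with $i>c$, and choose a basis of $V_r$, so that each basis element
 maps to zero or to some $w_i^q$, with no $i$ repeated. Now $\EE_r$ is the
 Koszul complex of a regular sequence, tensored with $\Lambda(V_{r+1})$,
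 where $V_{r+1}$ is the kernel of $d_r$ on $V_r$. Its homology has the
 stated form. As $c\leq d$, only finitely many differentials are nonzero.
\end{proof}

\begin{corollary}\label{cor-even}
 If $E\ot_BE$ is finite then $B$ and $E\ot_BE$ are both even, and
 $\EE_\infty=k[w_1,\dots,w_d]/(w_1^{q_1},\dots,w_d^{q_d})$.
\end{corollary}
\begin{proof}
 Finiteness of $\EE_\infty$ means that $c=d+e$. As $c\leq d$, this forces
 $e=0$ and $V_\infty=0$.
\end{proof}

\begin{corollary}\label{cor-pi-finite-even}
 If $G$ is a $\pi$-finite loop space then $K_*G$ is even.
\end{corollary}
\begin{proof}
 All the groups $K_*\Om^jG$ have finite dimension, and $\Om^jG$ is
 contractible for large $j$. Work downwards, applying case~(ii) of the
 previous corollary to identity components.
\end{proof}

\section{Ghost maps}
\label{sec-ghosts}

Passage to the augmentation ideal $R\mapsto\ov{R}$ identifies augmented
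algebras with nonunital algebras. In this pointed category the loop functor
$\Om$ is given by $\Sigma^{-1}$ on underlying modules, and its left adjoint
is $R\mapsto E\ot_RE$. Thus a pointed map $\spec(R')\to\Om\spec(R)$ is the
same as a map $\ov{R}\to\Om\ov{R'}$ of nonunital algebras.

\begin{definition}
 A map of nonunital algebras is a \emph{ghost} if it is zero on all homotopy
 groups.
\end{definition}

In a triangulated category, a long enough composite of ghosts out of an
object of finite projective dimension is null~\cite{ch:itc}. We prove a
multiplicative version, using the resolution of mapping spaces that
underlies Goerss--Hopkins obstruction theory~\cite{goho:msc}.

Let $\PP$ be the free nonunital algebra monad on $\CM$. Rezk~\cite{re:ccp}
constructs a monad $\TT$ on $E_0$-modules, with a natural map
$\TT\pi_0M\to\pi_0\PP M$ compatible with the monad structures. (We use the
nonunital version, in degree zero.) Thus $\pi_0J$ is a $\TT$-algebra for
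every nonunital algebra $J$. We need the following facts
from~\cite{st:mes,re:ccp,re:rpo}; there is also an account
in~\cite[Sections 3 and 4]{bere:bkf}.
\begin{itemize}
 \item[(T1)] If $F$ is a free $E_0$-module then $E_0\oplus\TT F$ is a
  polynomial algebra. If $M$ is even and $\pi_0M$ is the completion of $F$,
  then $\PP M$ is even and $\pi_0\PP M$ is the completion of $\TT F$.
 \item[(T2)] There is a ring $\Delta$ containing $E_0$, and free as a left
  $E_0$-module, which acts naturally on the indecomposables $QI=I/I^2$ of
  any $\TT$-algebra $I$. We have $Q\TT F=\Delta\ot_{E_0}F$.
 \item[(T3)] A $\Delta$-module that is projective over $E_0$ has projective
  dimension at most $n$ over $\Delta$. Indeed, $\Delta$ is Koszul and its
  Koszul resolution has length $n$.
\end{itemize}

\begin{proposition}\label{prop-ghost}
 Let $R$ be a finite even augmented algebra, and suppose that the local ring
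 of $K_*R$ at the augmentation is a complete intersection. Then any
 composite
 \[ \ov{R}\to J_1\to J_2\to\dots\to J_{n+2} \]
 of $n+2$ ghosts is null as a map of nonunital algebras.
\end{proposition}
\begin{proof}
 Put $I=\pi_0\ov{R}$, and let $J$ be any nonunital algebra. The bar
 resolution $\PP^{\bullet+1}\ov{R}$ gives
 \[ \Map(\ov{R},J)=\Tot Y^\bullet(J),\qquad
    Y^s(J)=\Map_\CM(\PP^s\ov{R},J). \]
 This cosimplicial space is pointed by the zero map. By~(T1) the module
 $\PP^s\ov{R}$ is a sum of copies of $E$ indexed by a basis of $\TT^sI$, so
 \[ \pi_tY^s(J)=\Hom_{E_0}(\TT^sI,\pi_tJ)
               =\Hom_\TT(\TT^{s+1}I,\pi_0\Om^tJ). \]
 For $t\geq1$ the product on $\pi_0\Om^tJ$ is zero. Using~(T2), we obtain an
 isomorphism of cosimplicial groups
 \[ \pi_tY^\bullet(J)=\Hom_\Delta(Q_\bullet,\pi_tJ),\qquad
    Q_\bullet=Q\TT^{\bullet+1}I. \]

 The $Q_s$ are free $\Delta$-modules. Moreover $E_0\oplus\TT^{\bullet+1}I$
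 is a simplicial resolution of $\pi_0R$ by polynomial algebras, so over
 $E_0$ the complex $Q_\bullet$ is the cotangent complex of $\pi_0R$ at the
 augmentation. The ring $\pi_0R$ is finite and free over $E_0$, so our
 hypothesis makes it a relative complete intersection there. Thus
 $Q_\bullet$ is chain homotopy equivalent over $E_0$ to a complex of free
 modules in degrees $0$ and $1$. It follows that the cokernel $Z$ of
 $Q_2\to Q_1$ is projective over $E_0$, and that $Q_{\geq1}$ resolves it.
 For $s\geq2$ we now have $\pi^s\pi_tY^\bullet=\Ext^{s-1}_\Delta(Z,\pi_tJ)$,
 so~(T3) gives
 \begin{equation}\label{eq-vanishing}
  \pi^s\pi_tY^\bullet(J)=0\qquad\text{for $s\geq n+2$ and $t\geq1$.}
 \end{equation}

 Let $f_s\colon\ov{R}\to J_s$ be the composite of the first $s$ ghosts. We
 claim that $f_s$ has trivial image in $\pi_0\Tot_{s-1}Y^\bullet(J_s)$. For
 $s=1$ this holds because $\pi_0Y^0(J_1)=\Hom(I,\pi_0J_1)$. If it holds for
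 $s$, then the image of $f_s$ in $\pi_0\Tot_s$ comes from the fibre of
 $\Tot_s\to\Tot_{s-1}$ over the basepoint. By~\cite[X.6]{boka:hlc}, $\pi_0$
 of this fibre is naturally a subgroup of
 $\pi_sY^s(J_s)=\Hom(\TT^sI,\pi_sJ_s)$. The next ghost annihilates this
 group, which proves the claim for $s+1$.

 In particular $f=f_{n+2}$ is a point of $\Tot$ that is null in
 $\Tot_{n+1}$. Suppose that we have a nullhomotopy of $f$ in $\Tot_{s-1}$,
 where $s\geq n+2$. The obstruction to finding one in $\Tot_s$ with the same
 image in $\Tot_{s-2}$ lies in
 $\pi^s\pi_sY^\bullet$~\cite[Section 5]{bo:hss}, which is zero
 by~\eqref{eq-vanishing}. We thus obtain a compatible sequence of
 nullhomotopies, and so $f$ is null.
\end{proof}

\begin{theorem}\label{thm-parity}
 Let $\CG_0$ be a finite even group scheme, let $\CG_1,\dots,\CG_{n+2}$ be
 even pointed schemes, and suppose given pointed maps
 $\CG_{j+1}\to\Om\CG_j$. Then the composite
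 \[ \CG_{n+2}\to\Om\CG_{n+1}\to\dots\to\Om^{n+2}\CG_0 \]
 is null.
\end{theorem}
\begin{proof}
 Write $\CG_j=\spec(H_j)$. The composite is adjoint to
 \[ \ov{H}_0\to\Om\ov{H}_1\to\dots\to\Om^{n+2}\ov{H}_{n+2}. \]
 The homotopy groups of consecutive terms are concentrated in opposite
 parities, so each map is a ghost. The description of $L$ in
 Section~\ref{sec-bar} shows that the proposition applies to $H_0$.
\end{proof}

\section{Dualisable algebras}
\label{sec-algebras}

Call a scheme \emph{constant} if it is equivalent to $\un{X}$ for some
$X\in\CF$. By Corollary~\ref{cor-constant}, each component of a finite group
scheme has a point, and so is a translate of the identity component. Thus a
finite group scheme is constant as soon as its identity component is.

\begin{lemma}\label{lem-deloop}
 Let $\CX$ be a finite pointed scheme with a single component. If $*\to\CX$
 is finite and $\Om\CX$ is constant, then $\CX$ is constant.
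\end{lemma}
\begin{proof}
 Write $\CX=\spec(R)$ and $G=\Om\CX(E)$. Then $G\in\CF$, and the canonical
 map $E\ot_RE\to E^G$ is an equivalence. This algebra is even by
 Corollary~\ref{cor-pi-finite-even}. The inclusion $BG\to\CX(E)$ gives a map
 $R\to E^{BG}$, and a compatible equivalence of cosimplicial algebras
 $E^{\ot_R(\bullet+1)}\to E^{G^\bullet}$. Corollary~\ref{cor-descent} shows
 that $R\simeq E^{BG}$.

 The group $G$ acts on $E$ as an $R$-algebra. The resulting ring map
 $E[G]\to\End_R(E)$ is dual to $E\ot_RE\to E^G$, so it is an equivalence. As
 $E$ is indecomposable, the finite $E_0$-algebra $\pi_0E[G]$ has no
 nontrivial idempotents, and it is therefore local. So is its quotient
 $k[\pi_0G]$, which means that $\pi_0G$ is a $p$-group. Thus
 $X=\tau_{\leq n}BG$ lies in $\CF$, and $E^{BG}\simeq E^X$ by
 Theorem~\ref{thm-quoted}(a).
\end{proof}

\begin{proposition}\label{prop-constant}
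 Let $\CX$ be a finite pointed scheme such that $*\to\Om^j\CX$ is finite for
 $0\leq j\leq n+2$. If $p=2$, suppose also that $\Om\CX$ is even. Then the
 component of the basepoint is constant.
\end{proposition}
\begin{proof}
 By taking pullbacks we see that $\Om^j\CX$ is finite for $1\leq j\leq n+3$.
 These group schemes are all even, by case~(i) of Corollary~\ref{cor-even}.
 Apply Theorem~\ref{thm-parity} with $\CG_j=\Om^{j+1}\CX$ and identity maps.
 It shows that the identity map of $\Om^{n+3}\CX$ is null, so
 $\Om^{n+3}\CX=*$. Repeated use of Lemma~\ref{lem-deloop} now shows that
 $\Om^{n+2}\CX,\dots,\Om\CX$ are constant, and finally that the base
 component of $\CX$ is constant.
\end{proof}

\begin{theorem}\label{thm-algebras}
 Suppose that $p$ is odd. For a $K(n)$-local commutative $E$-algebra $R$,
 the following are equivalent.
 \begin{itemize}
  \item[(a)] $R\simeq E^X$ for some $X\in\CF$.
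  \item[(b)] $R$ is $m$-dualisable for all $m$.
  \item[(c)] $R$ is $(n+4)$-dualisable.
 \end{itemize}
 The functors $X\mapsto E^X$ and $R\mapsto\Map(R,E)$ give a contravariant
 equivalence between $\CF$ and the $\infty$-category of such algebras. The
 same holds for $p=2$ if we add to~(b) and~(c) the condition that $E\ot_RE$
 is even for every map $R\to E$.
\end{theorem}
\begin{proof}
 For $X\in\CF$, Corollary~\ref{cor-constant} shows that
 $\un{X}^{S^j}=\un{X^{S^j}}$ and that the iterated diagonals are finite.
 Also $\Om\un{X}=\un{\Om X}$ is even for every basepoint, by
 Corollary~\ref{cor-pi-finite-even}. Thus~(a) implies~(b), which
 implies~(c).

 Assume~(c), and put $\CX=\spec(R)$. Each component has a point. For any
 such basepoint and $0\leq j\leq n+2$, the map $*\to\Om^j\CX$ is a pullback
 of $\CX\to\CX^{S^j}$, so it is finite. By Proposition~\ref{prop-constant}
 every component is constant, which gives~(a). The equivalence of categories
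 now follows from Corollary~\ref{cor-constant}.
\end{proof}

\begin{example}
 Take $n=1$, so that $E$ is complex $K$-theory with coefficients in the Witt
 ring $W(k)$. For odd $p$, the $5$-dualisable algebras are exactly the
 $E^{BG}$, where $G$ is a finite groupoid whose automorphism groups are
 $p$-groups. In particular, $\pi_0$ of any such algebra has the form
 $W(k)\ot R(G)$.
\end{example}

\begin{remark}
 The definition of $m$-dualisability makes sense over the $K(n)$-local
 sphere, which is the setting of~\cite{st:kld}, and the condition is
 preserved by extension of scalars. For odd $p$, every $(n+4)$-dualisable
 commutative algebra over that sphere therefore becomes $E^X$ after
 tensoring with $E$, for a unique $X\in\CF$.
\end{remark}

\section{Commutative group schemes}
\label{sec-cartier}

By a \emph{finite flat commutative group scheme} we mean a grouplike
$E_\infty$-monoid in schemes whose algebra of functions is finite and even.
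We do not require strict commutativity. For these objects all the higher
duality conditions turn out to be automatic.

\begin{theorem}\label{thm-cartier}
 For any prime $p$, every finite flat commutative group scheme over $E$ is
 constant. The functor $\CG\mapsto\CG(E)$ is an equivalence from such group
 schemes to connective spectra for which $\pi_0$ is finite,
 $\pi_1,\dots,\pi_n$ are finite $p$-groups, and $\pi_j=0$ for $j>n$.
\end{theorem}
\begin{proof}
 By Corollary~\ref{cor-unit-finite} the map $*\to\CG$ is finite, so $\Om\CG$
 is finite. By Corollary~\ref{cor-even} it is even, and so it is again a
 finite flat commutative group scheme. By induction $*\to\Om^j\CG$ is finite
 for all $j$, and Proposition~\ref{prop-constant} shows that $\CG$ is
 constant.

 The functor $X\mapsto\un{X}$ is fully faithful on $\CF$ and preserves
 products. It therefore identifies grouplike $E_\infty$-monoids in $\CF$
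 with those in constant schemes. The former are the spectra in the
 statement, and the latter are all even by
 Corollary~\ref{cor-pi-finite-even}.
\end{proof}

\begin{corollary}
 Let $G$ be an infinite loop space such that $K(n)_*G$ has finite rank and
 is concentrated in even degrees. Then there is an infinite loop map from
 $G$ to a $\pi$-finite space that is a $K(n)$-equivalence.
\end{corollary}
\begin{proof}
 The theorem applies to $\un{G}$. Thus $G'=\un{G}(E)$ lies in $\CF$ and the
 counit $\un{G'}\to\un{G}$ is an equivalence. The unit $G\to G'$ induces a
 section of this map.
\end{proof}

\section{Loop spaces}
\label{sec-loops}

If $G$ is a loop space and $K_*G$ has finite dimension then $\un{G}$ is a
group scheme. To use Theorem~\ref{thm-parity} we must compare $\Om\un{G}$
with $\un{\Om G}$. They can differ, as one sees by taking $G=K(\Z/p,n+1)$.
The next two results show that this is the only kind of discrepancy.

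\begin{proposition}\label{prop-EM}
 Let $G$ be a connected loop space such that $K_*G$ and $K_*\Om G$ are even
 and of finite dimension. Put $H=E^G$ and $H'=E\ot_HE$, and let
 $\theta\colon H'\to E^{\Om G}$ be the canonical map. Then $H'$ is finite
 and even, and
 \[ \theta^\vee\colon K_*\Om G\to(K_*H')^\vee \]
 is the projection onto the local factor $L$ at the augmentation.
\end{proposition}
\begin{proof}
 Put $C=E^{\Om G}$. The map $\theta$ is part of a map of cosimplicial
 algebras $(H')^{\ot\bullet}\to C^{\ot\bullet}$ under $H$, so $\theta^\vee$
 is a ring map.

 Let $B_s$ be the $s$'th stage of the bar construction $B\Om G\simeq G$, so
 that $B_0=*$ and $B_1=\Sigma\Om G$. Let $F^s$ be the fibre of
 $H\to E^{B_{s-1}}$. This multiplicative filtration gives the spectral
 sequence $\EE_r\Rightarrow K^*G$ of Section~\ref{sec-bar}, case~(ii). The
 space $V$ consists of the primitives in $K^*\Om G$, and it has dimension
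 $d$. Corollary~\ref{cor-even} shows that $K^*G$ is local, and that its
 maximal ideal $\nn$ is minimally generated by $d$ elements of filtration
 two.

 Let $N$ be the fibre of $E\to C$, with $H$ acting through $E$. As
 $E^{B_1}=E\times_CE$, we have a fibre sequence of $H$-modules
 $F^2\to F^1\to N$. The adjoint map $E\ot_HF^1\to N$ is the desuspension of
 the map $H'/E\to C/E$ induced by $\theta$. By parity we get a short exact
 sequence
 \[ 0\to\widetilde{K}^*\Om G\xrightarrow{\ \partial\ }K_*F^2\to\nn\to0. \]

 We first claim that $\partial V\subseteq\nn\,K_*F^2$. As $d_1$ kills $V$,
 the elements of $\partial V$ come from $K_*F^3$. Consider any
 $\eta\in K_*F^s$ with $s\geq3$. Its image in $\EE_1^s$ is a permanent
 cycle, so it is a polynomial in the $y_i$ modulo boundaries. There are no
 differentials from filtration zero, and by Lemma~\ref{lem-pages} the
 differential from filtration one to filtration $s$ has polynomial values.
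 We therefore need only boundaries coming from filtration at least two, and
 these lift to the kernel of $K_*F^s\to K_*F^2$. The polynomial is zero or
 homogeneous of degree $s/2\geq2$. It follows that the image of $\eta$ in
 $K_*F^2$ lies in $\nn\,K_*F^2$ modulo the image of $K_*F^{s+1}$. These
 images form a Hausdorff filtration of a finite-dimensional space, so they
 are eventually zero. This proves the claim.

 Next let $W\subseteq K_*H'$ be the second stage of the increasing
 filtration associated with $\Tor^{K^*G}(k,k)$. We claim that
 $V\subseteq\theta(W)$. Choose a finite free $H$-module $P$ and a map
 $P\to F^2$ that is surjective on $K_*$. Let $P'$ be the fibre of
 $P\to F^1$. We get a map $\rho\colon P'\to\Sigma^{-1}N$ of fibres. Given
 $a\in V$, the first claim provides $b\in\nn\,K_*P$ with image $\partial a$.
 Then $b$ lies in $K_*P'$, and $\rho(b)=a$ because $\partial$ is injective.
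 Consider the exact sequence
 \[ K_*(E\ot_H\Sigma^{-1}F^1)\to K_*(E\ot_HP')\to
    K_*(E\ot_HP)=K_*P/\nn\,K_*P. \]
 The element $1\ot b$ of the middle group maps to zero. It thus comes from
 an element $\xi$ of the first group, which we identify with the
 augmentation ideal of $K_*H'$, and we have $\theta(\xi)=a$. The filtration
 can be computed from any free resolution of the $H$-module
 $E$~\cite[IV.5]{ekmm:rma}. We use one that begins with $H\to E$ and
 $P\to F^1$. As $b$ lifts to the next free module, we see that $\xi\in W$.
 This proves the second claim.

 The space $W$ is spanned by $1$, odd elements of filtration one, products
 of two such elements, and even lifts $\phi_1,\dots,\phi_d$ of the classes
 $\phi x_i$ for $K^*G$. We choose these lifts in the augmentation ideal. As
 $C$ is even, $\theta$ kills the odd elements and their products. The second
 claim now forces $\theta(\phi_1),\dots,\theta(\phi_d)$ to be a basis of
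 $V$. As $V$ is dual to the indecomposables of $L$, there are nilpotent
 elements $t_i\in L\subseteq K_*\Om G$ with
 $\langle t_i,\theta(\phi_j)\rangle=\delta_{ij}$.

 Let $\EE'_r\Rightarrow L'=(K_*H')^\vee$ be the spectral sequence of
 Section~\ref{sec-bar}, case~(i), with polynomial generators
 $y'_1,\dots,y'_d$. The functional $\theta^\vee(t_i)$ is detected by $y'_i$,
 so each $y'_i$ is nilpotent in $\EE'_\infty$. Thus $c=d$ in
 Lemma~\ref{lem-pages}. It follows that $H'$ is finite and even, and that
 $L'$ is local and minimally generated by the $\theta^\vee(t_i)$. In other
 words, $\theta^\vee$ gives a surjection $L\to L'$ that is bijective on
 indecomposables.

 Finally, we show that the kernel $J$ of this surjection is zero. The map
 $(H')^{\ot\bullet}\to C^{\ot\bullet}$ gives a map of spectral sequences
 that starts with $\Ext_{L'}(k,k)\to\Ext_L(k,k)$. Take an element of $\nn$
 detected by $y_i$. By parity its image in $K_*\Tot((H')^{\ot\bullet})$ has
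 filtration at least two, so $y_i$ comes from $\Ext^2_{L'}(k,k)$. Products
 of classes in $\Ext^1$ are also in the image, so the map is surjective on
 $\Ext^2$. Both $L$ and $L'$ are even commutative Hopf algebras with $d$
 minimal generators, so their $\Ext^2$ groups have equal dimension. The map
 is thus bijective on both $\Ext^1$ and $\Ext^2$. The change of rings
 sequence
 \[ \Ext^1_{L'}(k,k)\to\Ext^1_L(k,k)\to\Hom_L(J,k)\to
    \Ext^2_{L'}(k,k)\to\Ext^2_L(k,k) \]
 gives $\Hom_L(J,k)=0$, so $J=0$.
\end{proof}

\begin{corollary}\label{cor-EM}
 With $G$ as above, the map $\un{\Om G}\to\Om\un{G}$ becomes an equivalence
 after applying $\Om^{n+2}$.
\end{corollary}
\begin{proof}
 Let $\CN=\spec(C\ot_{H'}E)$ be the kernel of this map of group schemes. It
 suffices to show that $\Om^{n+1}\CN=*$. The connected--\'etale splitting
 gives an isomorphism of Hopf algebras $K_*\Om G=L\ot k^A$, for some finite
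 abelian group $A$. By the proposition $K_*C=K_*H'\ot k[A]$. Thus $C$ is
 free over $H'$ and $K_*(C\ot_{H'}E)=k[A]$.

 The dual $D$ of $C\ot_{H'}E$ is a cocommutative coalgebra in $E_1$-algebras
 over $E$, with $K_*D=k^A$. By lifting idempotents we find that
 $D\simeq E^A$ as an $E_1$-algebra. For a finite set $S$, an $E_1$-map
 $E^S\to E$ is an $E^S$-module structure on $E$, and the space of these is
 the discrete set $S$. The $E_1$-algebras $E^S$ therefore span a symmetric
 monoidal subcategory opposite to that of finite sets. It follows that the
 coalgebra structure on $D$, with all its coherences, comes from the
 multiplication of $A$. Thus $\CN=\spec(E[A])$, and
 \[ \Om^{n+1}\CN=\spec(E[K(A,n+1)])=* \]
 by Theorem~\ref{thm-quoted}(a).
\end{proof}

\begin{theorem}\label{thm-spaces}
 Let $G$ be a loop space such that $K(n)_*\Om^jG$ has finite rank for
 $0\leq j\leq n+2$. If $p=2$, suppose also that these groups are
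 concentrated in even degrees. Then $\tau_{\leq n}G$ is $\pi$-finite, and
 $G\to\tau_{\leq n}G$ is a $K(n)$-equivalence.
\end{theorem}
\begin{proof}
 The group $\pi_jG=\pi_0\Om^jG$ is finite for $j\leq n+2$. For the rest we
 may assume that $G$ is connected. By case~(ii) of Corollary~\ref{cor-even},
 the group schemes $\CG_j=\un{\Om^jG}$ are even for $0\leq j\leq n+2$.
 Theorem~\ref{thm-parity} shows that the canonical map
 $\CG_{n+2}\to\Om^{n+2}\CG_0$ is null. Corollary~\ref{cor-EM}, applied to
 the identity components of the spaces $\Om^jG$, shows that this map becomes
 an equivalence after applying $\Om^{n+2}$. Thus $\Om^{2n+4}\un{G}=*$.

 The loop space $G'=\un{G}(E)$ therefore has only finitely many nonzero
 homotopy groups. Suppose that the highest one is $\pi=\pi_jG'$, with
 $j\geq n+2$. The connective cover $K(\pi,j)\to G'$ is adjoint to a map
 $\un{K(\pi,j)}\to\un{G}$. The source of this is a point by
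 Theorem~\ref{thm-quoted}(a), so the covering map is null. This is absurd,
 so $G'$ is $(n+1)$-truncated.

 The unit $G\to G'$ now factors through $\tau_{\leq n+1}G$. By adjunction,
 the algebra map $E^{\tau_{\leq n+1}G}\to E^G$ has a section. Let $Y\in\CF$
 be the $p$-localisation of $\tau_{\leq n}G$, and let $g\colon G\to Y$ be
 the evident map. The maps $\tau_{\leq n+1}G\to\tau_{\leq n}G\to Y$ are
 $K(n)$-equivalences, so we have an algebra map $s\colon E^G\to E^Y$ with
 $g^*s\simeq1$.

 By Corollary~\ref{cor-constant} we have $\Map(E^Y,E^Z)=\Map(Z,Y)$ for every
 space $Z$. Thus $sg^*\simeq f^*$ for some $f\colon Y\to Y$, and
 $g^*f^*\simeq g^*$ implies that $fg\simeq g$. As $g$ is surjective on
 homotopy groups, so is $f$. These groups are finite, so $f$ is an
 equivalence. Hence $g^*$ has both a left and a right inverse.
\end{proof}

This gives the converse to the duality theorems of~\cite{st:kld,holu:akl}
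for spaces.

\begin{corollary}\label{cor-spaces}
 Let $X$ be a connected space such that $K(n)_*\Om^jX$ has finite rank for
 $1\leq j\leq n+3$, and is concentrated in even degrees if $p=2$. Then
 $\tau_{\leq n+1}X$ is $\pi$-finite, and pullback along
 $X\to\tau_{\leq n+1}X$ is an equivalence on local systems of $K(n)$-local
 spectra. Moreover $X\to\tau_{\leq n}X$ is a $K(n)$-equivalence.
\end{corollary}
\begin{proof}
 Local systems on $X$ are modules over $L_{K(n)}\Sigma^\infty_+\Om X$, so
 the first statement follows from the theorem for $G=\Om X$. Taking bar
 constructions shows that $X\to\tau_{\leq n+1}X$ is a $K(n)$-equivalence,
 and Theorem~\ref{thm-quoted}(a) completes the proof.
\end{proof}

\section{Warnings}
\label{sec-warnings}

A single level of duality is not enough for Theorem~\ref{thm-algebras} or
Theorem~\ref{thm-spaces}. The group $S^3$ has Morava $K$-theory of finite
rank, but this has an odd part, so $S^3$ is not $K(n)$-equivalent to a
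$\pi$-finite loop space. Similarly $\un{S^1}$ shows that evenness cannot be
dropped from Theorem~\ref{thm-cartier}. Even finite groups can fail the
conditions of Theorem~\ref{thm-algebras} if they are not $p$-groups. For
$n=1$ and odd $p$, the Frobenius algebra $E^{B\Sigma_p}$ is local of rank
two. No $p$-group has exactly two conjugacy classes, so this algebra is not
$5$-dualisable.

The conclusion of Theorem~\ref{thm-spaces} cannot be improved to say that
$G$ itself is $\pi$-finite, because $\prod_{j\geq1}K(\Z/p,j)$ satisfies the
hypotheses. That theorem does not depend on the field $k$. By contrast, our
proofs of Theorems~\ref{thm-algebras} and~\ref{thm-cartier} use the size of
$k$ to find points on finite schemes. Over other residue fields we obtain
those results only after extending scalars, and over a finite field there
are nontrivial twisted forms.

Finally, there are two things that we have not proved. We do not know
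whether the evenness hypotheses at $p=2$ are redundant. They are there
because $K$ is not commutative, so that Section~\ref{sec-bar} does not apply
in the presence of odd classes. We also do not claim that the bound $n+4$ is
sharp. It seems possible that every smooth and proper algebra is already of
the form $E^X$. The main obstacle is that the proof of
Corollary~\ref{cor-unit-finite} uses commutativity of the group scheme.

\end{document}
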